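\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\eps}{\varepsilon}

\title[Stationary measures in a prescribed class]{Stationary measures in a prescribed class: Poisson boundaries and random diffeomorphisms of the circle and the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A nonsingular action of a countable group is shown to be a boundary of some random walk if and only if it is strongly approximately transitive, and the Poisson boundary of some random walk if and only if it is also amenable. We verify the first condition for the Lebesgue measure under finitely many $C^2$ diffeomorphisms of the circle or the interval, assuming only topological contraction. It follows that a minimal finitely generated group of $C^2$ circle diffeomorphisms carries a random walk with an absolutely continuous stationary measure exactly when its centralizer consists of absolutely continuous maps. This determines when a question of Navas has a positive answer. We also treat Alsed\`a--Misiurewicz systems with place-dependent probabilities.
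\end{abstract}

\maketitle

\section{Introduction}
\subsection{The main results}
Let $X$ be the circle or the interval $[0,1]$, let $f_1,\dots,f_N$ be orientation preserving homeomorphisms of $X$, and let $S$ be the semigroup of their compositions, the identity included. These maps can be iterated at random in two ways. One may pick $f_i$ with a probability $p_i(x)$ depending on the current position, or one may draw the maps independently from a probability distribution $m$ on $S$. In the second case a probability measure $\mu$ on $X$ is called \emph{$m$-stationary} if $\mu=\sum_g m(g)\,g\mu$, where $g\mu$ is the image of $\mu$ under $g$.

Uniqueness of $\mu$ is well understood for independent maps \cite{AM,DKN1,GH,Mal}. Czudek \cite{Cz} proved it for a family of Alsed\`a--Misiurewicz systems with place-dependent probabilities. Much less is known about which measures occur. Bara\'nski and \'Spiewak \cite{BS1,BS2} found many Alsed\`a--Misiurewicz systems whose stationary measure is singular. For $\mathrm{PSL}(2,\mathbb Z)$ and for the Ghys--Sergiescu action of Thompson's group, every finitely supported generating distribution gives a singular measure \cite{GL,DKN2}. Navas \cite[Question 18]{Nav} asked whether, for a minimal group of $C^2$ circle diffeomorphisms, \emph{some} distribution gives an absolutely continuous one. For lattices in $\mathrm{PSL}(2,\mathbb R)$ this is a theorem of Furstenberg \cite{Fur}. It was extended by Lyons and Sullivan \cite{LS} and, for quasiconformal and Gibbs measures, by Connell and Muchnik \cite{CM1,CM2}. These are the results closest to ours. They rely on Brownian motion or on negative curvature, and neither is available for a general group of diffeomorphisms.

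We first solve the problem of prescribing the measure class without any geometry. Let a countable semigroup $S$ with identity act on a standard probability space $(Y,\nu)$, with $g\nu\ll\nu$ for all $g\in S$. Following Jaworski \cite{Jaw}, we call the action \emph{strongly approximately transitive} if
\begin{equation}\tag{SAT}
\sup_{g\in S}\nu(g^{-1}A)=1\qquad\text{whenever }\nu(A)>0 .
\end{equation}
Boundaries and amenability are recalled in Section 2.

\begin{thm}\label{T1}
\textup{(a)} Condition \textup{(SAT)} holds if and only if there exist a distribution $m$ with support $S$ and an $m$-stationary measure $\mu$, equivalent to $\nu$, such that $(Y,\mu)$ is an $m$-boundary.

\textup{(b)} If $S$ is a group, then such $m$ and $\mu$ can be found with $(Y,\mu)$ the Poisson boundary of $(S,m)$ if and only if \textup{(SAT)} holds and the action is amenable.
\end{thm}

The necessity of the two conditions is due to Jaworski \cite{Jaw} and Zimmer \cite{Zim}. To our knowledge their sufficiency is new. Amenable actions were realized in \cite{CW,AEG} as boundaries of matrix-valued walks whose steps change with time. When $Y$ is a point, part (b) says that every amenable group carries a walk with trivial Poisson boundary. This is the theorem of Kaimanovich and Vershik \cite{KV} and Rosenblatt \cite{Ros}, from whom we borrow the idea of building $m$ as an inductively chosen infinite convex combination.

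We return to dimension one. A nondegenerate compact interval $I\subset X$ will be called \emph{contractible} if for every nonempty open interval $J\subset X$ there is $g\in S$ with $g(I)\subset J$. Our assumptions are:
\begin{enumerate}[({A}1)]
\item $f_1,\dots,f_N$ are $C^1$ diffeomorphisms with Lipschitz derivatives,
\item every compact arc different from the whole circle, respectively every compact interval in $(0,1)$, is contractible.
\end{enumerate}

\begin{thm}\label{T2}
Under \textup{(A1)} and \textup{(A2)}, some distribution with support $S$ has a stationary measure equivalent to the Lebesgue measure.
\end{thm}

For groups acting on the circle we can drop (A2) and say exactly when the answer to the question of Navas is positive.

\begin{thm}\label{T3}
Let $G$ be a group generated by finitely many orientation preserving circle diffeomorphisms satisfying \textup{(A1)}, and suppose that all its orbits are dense. The following are equivalent.
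\begin{enumerate}[\upshape(i)]
\item Some distribution with support $G$ has an absolutely continuous stationary measure.
\item Every orientation preserving homeomorphism commuting with $G$ is absolutely continuous.
\end{enumerate}
\end{thm}

Unless $G$ is conjugate to a group of rotations, the homeomorphisms in (ii) form a finite cyclic group, which is trivial for proximal actions \cite{Ghys}. Arnold's diffeomorphisms with singular invariant measure \cite{Arn} show that (ii) can fail.

The main work in Theorems \ref{T2} and \ref{T3} is to prove (SAT). This is stronger than ergodicity of the Lebesgue measure, which is the subject of a question of Ghys and Sullivan (see \cite{DKN2,DKN3,Cz2}). Ergodicity is obtained along the way, but we must also expand sets that are not invariant.

The last result concerns the systems of \cite{Cz}. Fix $1/2\le y_0<x_0<1$. Let $f_0$ be the increasing homeomorphism of $[0,1]$ which is affine on $[0,x_0]$ and on $[x_0,1]$ and sends $x_0$ to $y_0$, and let $f_1(x)=1-f_0(1-x)$. Let $p_0,p_1$ be positive Dini continuous functions on $[0,1]$ with sum $1$, such that $\sum_i p_i(x)\log f_i'(x)>0$ for $x=0,1$. By \cite{Cz}, the resulting chain has a unique stationary measure $\mu_*$ on $(0,1)$.

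\begin{thm}\label{T4}
The measure $\mu_*$ is equivalent to an $m$-stationary measure for some distribution $m$, independent of the position, on the semigroup generated by $f_0,f_1$.
\end{thm}

\section{Notation}

For a measure $m$ on $S$ and a measure $\sigma$ on $Y$ or on $S$, we put $m\sigma=\sum_g m(g)\,g\sigma$. The total variation norm is $\|\cdot\|$. The atom of a partition $\mathcal P$ containing $y$ is $\mathcal P(y)$.

Let $g_1,g_2,\dots$ be independent with law $m$, and put $w_n=g_1\cdots g_n$. If $m\mu=\mu$, then $w_n\mu(A)$ is a bounded martingale for each measurable $A$. The space $(Y,\mu)$ is an \emph{$m$-boundary} if, for every $A$, its limit lies in $\{0,1\}$ almost surely. A function $h$ on $S$ is \emph{harmonic} if $h(s)=\sum_g m(g)h(sg)$. A boundary is the \emph{Poisson boundary} if every bounded harmonic function has the form $h(s)=\int\varphi\,d(s\mu)$ with $\varphi\in L^\infty(\mu)$.

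A \emph{kernel} is a measurable family $(\beta_y)_{y\in Y}$ of probability measures on $S$. An action of a group $S$ is \emph{amenable} if for every finite $K\subset S$ and every $\eps>0$ there is a kernel with
\begin{equation}\label{reiter}
\int\|s\beta_y-\beta_{sy}\|\,\nu(dy)<\eps\qquad\text{for } s\in K .
\end{equation}
This is equivalent to Zimmer's definition \cite{AEG,AR}.

On the circle $\mathbb R/\mathbb Z$ the Lebesgue measure is written $|\cdot|$. We use the three shifted dyadic \emph{grids} $i=0,1,2$, whose arcs of generation $n\ge1$ are
$$2^{-n}\big([0,1)+j+(-1)^n i/3\big),\qquad j\in\mathbb Z .$$
Within a grid, each arc is the union of two arcs of the next generation. The endpoints of generation $n$ of the three grids are $2^{-n}/3$ apart. Hence a closed arc shorter than $2^{-n}/3$ lies in an arc of generation $n$ for at least two of the grids.

We write $a\lesssim b$ for $a\le Cb$, where $C$ is an absolute constant unless stated otherwise.

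\section{The proof of Theorem 1}

\begin{proof}[Proof of necessity]
Let $(Y,\mu)$ be a boundary and let $\mu(A)>0$. The limit of $w_n\mu(A)$ has mean $\mu(A)$, so it equals $1$ with positive probability. Since $\nu$ is equivalent to $\mu$, (SAT) follows. The action of a group on its Poisson boundary is amenable by \cite{Zim}.
\end{proof}

Assume now (SAT). If $\rho\ll\nu$ is a probability measure and $\nu(A)>0$, then absolute continuity gives
\begin{equation}\label{satrho}
\sup_{g\in S} g\rho(A)=1 .
\end{equation}
Jaworski \cite{Jaw} observed that convex combinations of the measures $g\rho$ then approximate $\nu$ in norm. We need the following refinement.

\begin{lem}\label{L1}
Let $\rho\ll\nu$ be a probability measure, $\mathcal P$ a finite partition of $Y$, and $\eps>0$. There is a kernel $\gamma$ such that, with $m_\gamma=\int\gamma_y\,\nu(dy)$,
\begin{equation}\label{conc}
\int \gamma_y\rho\,(\mathcal P(y))\,\nu(dy)>1-\eps
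\end{equation}
and $\|m_\gamma\rho-\nu\|<\eps$. If $S$ is a group acting amenably and $K\subset S$ is finite, then $\gamma$ can be chosen to satisfy \eqref{reiter} as well.
\end{lem}

\begin{proof}
Let $\Gamma$ be the convex set of kernels satisfying \eqref{conc} and, in the amenable case, \eqref{reiter}. Let $\mathcal P'$ be a finite partition refining $\mathcal P$, and let $0<\eps'\le\eps$. We claim that some $\gamma\in\Gamma$ satisfies \eqref{conc} with $\mathcal P',\eps'$ in place of $\mathcal P,\eps$.

If \eqref{reiter} is not required, use \eqref{satrho} to choose, for each atom $P$ of $\mathcal P'$ of positive measure, an element $g_P$ with $g_P\rho(P)>1-\eps'$. Let $\gamma_y$ be the point mass at $g_{\mathcal P'(y)}$.

In the amenable case take $\beta$ as in \eqref{reiter}, and a finite set $K'$ with $\int\beta_y(K')\,\nu(dy)>1-\eps'/2$. Put $\mathcal R=\bigvee_{g\in K'}g^{-1}\mathcal P'$. For each atom $R$ of $\mathcal R$ of positive measure choose $h_R$ with $h_R\rho(R)>1-\eps'/2$. For almost every $y$ we may define $\gamma_y$ as the image of $\beta_y$ under
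$$\pi_y(g)=g\,h_{\mathcal R(g^{-1}y)} .$$
If $g\in K'$, then $g$ maps $\mathcal R(g^{-1}y)$ into $\mathcal P'(y)$, so $\pi_y(g)\rho\,(\mathcal P'(y))>1-\eps'/2$. This gives \eqref{conc} for $\mathcal P',\eps'$. Moreover $\pi_{sy}(sg)=s\pi_y(g)$. Thus $s\gamma_y$ and $\gamma_{sy}$ are the images of $s\beta_y$ and $\beta_{sy}$ under the same map $\pi_{sy}$, and $\gamma$ inherits \eqref{reiter}. The claim is proved.

For such $\gamma$ we have $|m_\gamma\rho(A)-\nu(A)|<\eps'$ whenever $A$ is a union of atoms of $\mathcal P'$. As $\mathcal P'$ and $\eps'$ are arbitrary, $\nu$ lies in the weak closure of the convex set $\{m_\gamma\rho:\gamma\in\Gamma\}\subset L^1(\nu)$. By Mazur's theorem it lies in the norm closure.
\end{proof}

\begin{proof}[Construction of $m$ and $\mu$]
Put $s_n=1/(n+1)!$ and $t_n=s_n-s_{n+1}$ for $n\ge0$. Fix an increasing sequence of finite partitions $\mathcal Q_n$ generating the $\sigma$-algebra of $Y$, and finite sets $F_n$ increasing to $S$. Let $m_0$ be any distribution with support $S$. Given $m_0,\dots,m_{n-1}$, define
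$$M_n=\sum_{j<n}t_jm_j,\qquad \kappa_n=s_n\sum_{k\ge0}M_n^k,\qquad \rho_n=\kappa_n\nu .$$
The mass of $M_n$ is $1-s_n$. Hence $\kappa_n$ and $\rho_n$ are probability measures, $\rho_n\ll\nu$, and
\begin{equation}\label{resolv}
\rho_n-M_n\rho_n=s_n\nu .
\end{equation}
Choose a finite set $K_n$ with $\kappa_n(K_n)>1-2^{-n}$. Apply Lemma \ref{L1} to
$$\rho=\rho_n,\qquad \mathcal P=\mathcal P_n:=\bigvee_{k\in K_n}k^{-1}\mathcal Q_n,\qquad \eps=2^{-n},\qquad K=F_nK_n .$$
Call the resulting kernel $\gamma^n$ and put $m_n=m_{\gamma^n}$. Finally let $m=\sum_{n\ge0}t_nm_n$.

By \eqref{resolv}, the difference $\sigma=\rho_{n+1}-\rho_n$ satisfies
$$\sigma-M_{n+1}\sigma=t_n(m_n\rho_n-\nu).$$
The left side has norm at least $s_{n+1}\|\sigma\|$, so $\|\sigma\|\le(n+1)2^{-n}$. Therefore $\rho_n$ converges in norm to a probability measure $\mu\ll\nu$, and \eqref{resolv} gives $m\mu=\mu$. Since $m$ has full support, $g\mu\ll\mu$ for all $g$. By \eqref{satrho} with $\rho=\mu$, this implies $\nu\ll\mu$.
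\end{proof}

\begin{proof}[Proof of sufficiency]
Generate each step of the walk by drawing a label $j$ with probability $t_j$ and then an element with law $m_j$. Let $T_n$ be the first time at which the label is at least $n$. These stopping times are finite and tend to infinity almost surely. The law of $w_{T_n}$ is $\kappa_n\big(s_n^{-1}\sum_{j\ge n}t_jm_j\big)$, which differs from $\kappa_nm_n$ by at most $2/(n+2)$ in norm.

Let $A$ be a union of atoms of some $\mathcal Q_j$, let $n\ge j$, and write $\chi(t)=\min(t,1-t)$. For $k\in K_n$ the set $k^{-1}A$ is a union of atoms of $\mathcal P_n$. Hence
$$\chi(kg\rho_n(A))\le 1-g\rho_n(\mathcal P_n(y))\qquad\text{for all $g$ and $y$.}$$
Integrating against $\gamma^n_y(dg)\,\nu(dy)$ and $\kappa_n(dk)$, and using $\|\rho_n-\mu\|\to0$, we get $\mathbb E\chi(w_{T_n}\mu(A))\to0$. So the limit of $w_n\mu(A)$ lies in $\{0,1\}$. This extends to all measurable sets, because $\mathbb E|w_n\mu(A)-w_n\mu(A')|\le\mu(A\triangle A')$. Part (a) is proved.

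In the amenable case let $h$ be harmonic with $|h|\le1$, and put $\varphi_n(y)=\int h\,d\gamma^n_y$. For $s\in F_n$ and $k\in K_n$, \eqref{reiter} gives
$$\Big|\int h\,d(skm_n)-\int\varphi_n(sky)\,\nu(dy)\Big|<2^{-n}.$$
By optional stopping, for each fixed $s$,
$$h(s)=\mathbb E\,h(sw_{T_n})=\int h\,d(s\kappa_nm_n)+o(1)=\int\varphi_n\,d(s\rho_n)+o(1)=\int\varphi_n\,d(s\mu)+o(1).$$
Any weak-$*$ limit point of $(\varphi_n)$ in $L^\infty(\mu)$ therefore represents $h$. This proves (b).
\end{proof}

\section{The proof of Theorem 2}

\begin{prop}\label{P1}
Assume \textup{(A1)}. If $I$ is contractible and $A\subset X$ has positive measure, then $\inf_{g\in S}|I\setminus g^{-1}A|=0$.
\end{prop}

Under (A2) this gives (SAT) for the Lebesgue measure, so Theorem \ref{T2} follows from Theorem \ref{T1}. The rest of the section proves the proposition. If $X=[0,1]$, we identify it affinely with an arc of the circle and extend the maps so that (A1) still holds.

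Fix $A$. Let $\Phi$ be the weak-$*$ closure in $L^\infty$ of the functions $1-\mathbf 1_{g^{-1}A}$, $g\in S$. For a finite absolutely continuous measure $\sigma$ put
$$v(\sigma)=\inf_{g\in S}\,g\sigma(A^c)=\min_{\varphi\in\Phi}\int\varphi\,d\sigma .$$
The functional $v$ is monotone, positively homogeneous and countably superadditive, and
\begin{equation}\label{inv}
v(\sigma)\le v(g\sigma)\qquad\text{for } g\in S .
\end{equation}
We write $v_P$ for its value on the normalized Lebesgue measure of an arc $P$. We have to show that $v_I=0$.

Let $\delta<1/100$. A \emph{$\delta$-chain} consists of arcs $T_k=(x_k,y_k)$ of length at most $\delta$ and points $z_k\in T_k$, $0\le k\le n$, such that
$$T_{k+1}=u_k(T_k),\qquad z_{k+1}=u_k(z_k),\qquad z_k\notin T_j\ \text{ for } j<k,$$
where each $u_k$ is one of the maps $f_i^{-1}$. Put $r_k=\min(z_k-x_k,\,y_k-z_k)$ and $Q_k=(z_k-r_k/400,\,z_k+r_k/400)$.

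\begin{prop}\label{P2}
There is $\delta>0$ with the following property. If, in a $\delta$-chain, $z_0$ is the midpoint of $T_0$ and $v_{T_0}<\eta$, then $v_{Q_n}\lesssim\eta$.
\end{prop}

We do not bound the distortion along the whole chain. Instead we show that both the distortion and the oscillation of $v$ are square summable, and that this is enough.

For each $k$ choose arcs $D_k'\subset D_k\subset E_k$ of one grid as follows. By the property of the three grids we can arrange
$$[z_k-r_k,z_k+r_k]\subset D_k,\quad |D_k|\le12r_k,\qquad \overline{T_k}\subset E_k,\quad |E_k|\le6|T_k| .$$
The length of $D'_k$ is the largest power of two not exceeding $r_k/1000$. It lies in $Q_k$, to the left of $z_k$ if $r_k=z_k-x_k$, and to the right otherwise.

\begin{lem}\label{L2}
The rectangles $(x_k,z_k)\times(z_k,y_k)$ are pairwise disjoint. Consequently, for every dyadic arc $P$,
$$\#\{k:D_k=P\}\lesssim1,\quad \#\{k:D'_k=P\}\lesssim1,\quad \sum_{k:\,E_k=P}r_k\lesssim|P|,\quad \sum_k r_k|T_k|\lesssim1 .$$
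\end{lem}

\begin{proof}
Suppose that $(s,t)$ lies in the rectangles with indices $j<k$. Then the arc from $s$ to $t$ contains $z_k$ and is contained in $T_j$, which is impossible. The $k$-th rectangle has area at least $r_k|T_k|/2$, lies in $E_k\times E_k$, and meets $D_k\times D_k$ in area at least $r_k^2$. Also $D_k$ is a bounded number of generations above $D'_k$. The estimates follow by comparing areas.
\end{proof}

As in the cross-ratio technique of one-dimensional dynamics \cite{MS}, we use on $T_k$ the coordinate
$$\tau_k(t)=\log\frac{(t-x_k)(y_k-z_k)}{(y_k-t)(z_k-x_k)} .$$
The arc $Z_k=\tau_k^{-1}[-\frac12,\frac12]$ lies within distance $2r_k/3$ of $z_k$. Within that distance $1/(2r_k)\le\tau_k'\le6/r_k$ and $|\tau_k''|\le9/r_k^2$. In particular $\tau_k(Q_k)\subset[-\frac1{64},\frac1{64}]$.

The map $\psi_k=\tau_{k+1}\circ u_k\circ\tau_k^{-1}$ is an increasing diffeomorphism of $\mathbb R$ fixing $0$. Let $\eps_k$ be the $C^{1/4}$ norm of $\log\psi_k'$ on $[-\frac12,\frac12]$, that is, the supremum norm plus the H\"older constant with exponent $1/4$.

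\begin{lem}\label{L3}
For small $\delta$, every $\delta$-chain satisfies $\sum_{k<n}\eps_k^2/r_k\le\omega(\delta)$. Here $\omega$ depends only on the maps, and $\omega(\delta)\to0$ as $\delta\to0$.
\end{lem}

\begin{proof}
In this proof constants may depend on the maps. There are finitely many maps and grids, and left and right play symmetric roles. So we may sum only over those $k$ for which $u_k$ is a given map $u$, the grid is a given one, and $r_k=z_k-x_k$.

For a dyadic arc $P$ let $c_P$ be the mean of $u''\in L^\infty$ over $P$. Let $\Delta_P=|c_{P'}-c_P|$, where $P'$ is either half of $P$. By orthogonality of the Haar functions,
$$\Sigma(\delta):=\sum_{|P|\le6\delta}|P|\Delta_P^2\longrightarrow0\qquad\text{as }\delta\to0 .$$
We use a dyadic variant of the coefficients of Dorronsoro \cite{Dor},
$$\beta(D)^2=\sum_{P\subset D}(|P|/|D|)^{5/4}\Delta_P^2 .$$
Summing geometric series gives $\beta(D)\lesssim1$ and $\sum_{|D|\le6\delta}|D|\beta(D)^2\lesssim\Sigma(\delta)$. By Lemma \ref{L2},
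\begin{equation}\label{betas}
\sum_k r_k\big(\beta(D_k)^2+\beta(E_k)^2+|T_k|^2\big)\lesssim\Sigma(\delta)+\delta .
\end{equation}

Put $F(t)=u'(t)-c_Dt$ on $D$, and integrate the Haar expansion of $F'$ from $t$ to $t'$. Only arcs $P$ containing $t$ or $t'$ contribute, each at most $\Delta_P|P|^{3/4}|t-t'|^{1/4}$. Since $\Delta_P\le\beta(D)(|D|/|P|)^{5/8}$, we get
\begin{equation}\label{holder}
|F(t)-F(t')|\lesssim\beta(D)\,|D|^{3/4}|t-t'|^{1/4}\qquad\text{for } t,t'\in D .
\end{equation}
Write $u[t,s]=(u(s)-u(t))/(s-t)$ and $R(t,s)=\partial_t u[t,s]$. Then
$$R(t,s)-\frac{c_D}2=\frac1{s-t}\int_0^1\big(F(t+\xi(s-t))-F(t)\big)\,d\xi .$$
For a function on $Z_k$ let $\|\cdot\|_k$ be its supremum norm plus $r_k^{1/4}$ times its H\"older constant with exponent $1/4$. This norm is submultiplicative. The distance from $x_k$ to $Z_k$ is comparable to $|D_k|$, and the distance from $y_k$ to $Z_k$ is comparable to $|E_k|$. So \eqref{holder} yields
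$$\|R(\cdot,x_k)-c_{D_k}/2\|_k\lesssim\beta(D_k),\qquad \|R(\cdot,y_k)-c_{E_k}/2\|_k\lesssim\beta(E_k).$$

We have $\tau_{k+1}\circ u=\tau_k+e$, where $e(t)=\log u[t,x_k]-\log u[t,y_k]+\mathrm{const}$. Therefore
$$\psi_k'\circ\tau_k=1+\frac{e'}{\tau_k'},\qquad e'(t)=\frac{R(t,x_k)}{u[t,x_k]}-\frac{R(t,y_k)}{u[t,y_k]} .$$
Also $\|1/\tau_k'\|_k\lesssim r_k$, and $\|1/u[\cdot,s]-1/u'(z_k)\|_k\lesssim|T_k|$ for $s=x_k,y_k$. Finally $|c_{D_k}-c_{D'_k}|\lesssim\beta(D_k)$. For small $\delta$ these estimates give
$$\eps_k\lesssim r_k\big(\beta(D_k)+\beta(E_k)+|T_k|+|c_{D'_k}-c_{E_k}|\big).$$
In view of \eqref{betas}, it remains to prove
\begin{equation}\label{doob}
\sum_k|D_k'|\,|c_{D'_k}-c_{E_k}|^2\lesssim\Sigma(\delta)+\delta .
\end{equation}

We first show that $D'_k\subsetneq D'_l$ implies $|E_k|\lesssim|D'_l|$. In this situation $r_k<r_l$, and any $t\in D_k'$ lies in both $(x_k,z_k)$ and $(x_l,z_l)$. By Lemma \ref{L2} the arcs $(z_k,y_k)$ and $(z_l,y_l)$ are disjoint. If $y_l\le z_k$, then $r_l\le z_k-t\le r_k$, which is false. Hence $y_k\le z_l$, so $y_k-z_k\le z_l-t\le r_l$ and $|T_k|\le2r_l$, as required.

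Let $\mathcal F$ consist of the arcs $D'_k$ and of all arcs of the grid having the largest dyadic length not exceeding $6\delta$. Let $H_k$ be the smallest member of $\mathcal F$ strictly containing $D'_k$. Either $E_k\subset H_k$, or, by the previous paragraph, $E_k$ is a bounded number of generations above $H_k$. In both cases
$$|c_{D'_k}-c_{E_k}|\lesssim\beta(E_k)+\max_{D'_k\subset P\subset H_k}|c_P-c_{H_k}| .$$
Fix $H\in\mathcal F$. The distinct arcs $D'_k$ with $H_k=H$ are disjoint. Apply Doob's $L^2$ inequality to the martingale $c_P-c_H$ on $H$, stopped on these arcs. With Lemma \ref{L2} it gives
$$\sum_{k:\,H_k=H}|D'_k|\max_{D'_k\subset P\subset H}|c_P-c_H|^2\lesssim\sum_P|P|\Delta_P^2,$$
where the last sum is over those $P$ for which $H$ is the smallest member of $\mathcal F$ containing $P$. Summing over $H$ and using \eqref{betas} proves \eqref{doob}.
\end{proof}

We turn to the oscillation of $v$. By superadditivity, the numbers $v_P$ form a nonnegative supermartingale on each grid, and so do their square roots. For a dyadic arc $D$ let $\mathbb E_j$ denote the average over the $2^j$ arcs $P$ lying $j$ generations below $D$. Given $\lambda>0$, define the nonnegative numbers
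$$d_j(D)=v_D-\mathbb E_jv_P,\qquad d'_j(D)=\sqrt{v_D}-\mathbb E_j\sqrt{v_P},$$
$$W(D)=\sum_{j\ge1}2^{-j/4}\Big(\frac{d_j(D)}\lambda+\frac{d'_j(D)}{\sqrt\lambda}\Big).$$

\begin{lem}\label{L4}
For every $\delta$-chain and every $\lambda>0$,
$$\sum_{k:\ v_{D_k}\le\lambda}r_kW(D_k)\lesssim1,\qquad \sum_{k:\ v_{D_k}>\lambda,\ v_{D'_k}\le\lambda/2}r_k\lesssim1 .$$
\end{lem}

\begin{proof}
Fix a grid, and consider the arcs $P$ contained in some dyadic $D$ with $v_D\le\lambda$. Telescoping below the maximal such $D$ gives $\sum_P|P|d_1(P)\le\lambda$. Now $|D|d_j(D)$ is the sum of $|P|d_1(P)$ over the arcs $P\subset D$ fewer than $j$ generations below $D$. Hence $\sum_{v_D\le\lambda}|D|d_j(D)\le j\lambda$. In the same way $\sum_{v_D\le\lambda}|D|d'_j(D)\le j\sqrt\lambda$. With Lemma \ref{L2} this proves the first estimate.

Suppose that a point lies in $D'_k$ for $M$ of the indices in the second sum. Each $D'_k$ is a bounded number of generations below $D_k$, and each dyadic arc is used a bounded number of times. So at this point the supermartingale makes at least $M/C-1$ upcrossings of $[\lambda/2,\lambda]$. By Doob's upcrossing inequality the mean number of upcrossings is at most $1$. Thus the sum of $|D'_k|$ over these indices is bounded.
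\end{proof}

\begin{lem}\label{L5}
Let $D$ be a dyadic arc with $v_D\le\lambda$. Let $\sigma$ and $\sigma'$ be measures on $D$ of equal mass, with densities $q$ and $q+h$. Suppose that on $D$
$$|q(t)-q(t')|\lesssim\frac{|t-t'|}{|D|^2},\qquad |h(t)-h(t')|\lesssim\frac{a\,|t-t'|^{1/4}}{|D|^{5/4}} .$$
Then $v(\sigma')-v(\sigma)\lesssim\lambda\,(W(D)+a^2)$.
\end{lem}

\begin{proof}
Choose $\varphi\in\Phi$ whose mean over $D$ is $v_D$. Its means $\varphi_P$ satisfy $\varphi_P\ge v_P$ and $\mathbb E_j\varphi_P=v_D$. We have $v(\sigma')\le\int\varphi q+\int\varphi h$.

Write $q=\sum_{P\subset D}\alpha_P\mathbf 1_P$, where $\alpha_D=\inf_Dq$ and, for smaller $P$, $\alpha_P$ is the infimum of $q$ over $P$ minus its infimum over the parent of $P$. If $P$ is $j\ge1$ generations below $D$, then $0\le\alpha_P\lesssim2^{-j}/|D|$. By superadditivity,
$$\int\varphi q-v(\sigma)\le\sum_P\alpha_P|P|(\varphi_P-v_P)\lesssim\sum_{j\ge1}2^{-j}d_j(D)\le\lambda W(D).$$

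The function $h$ has mean zero, so it is the sum of its dyadic martingale differences. The $j$-th of them is $O(a2^{-j/4}/|D|)$. Thus
$$\Big|\int\varphi h\Big|\lesssim a\sum_{j\ge1}2^{-j/4}\,\mathbb E_j|\varphi_P-v_D| .$$
We have $\mathbb E_j(\sqrt{\varphi_P}+\sqrt{v_D})^2\le4\lambda$ and
$$\mathbb E_j(\sqrt{\varphi_P}-\sqrt{v_D})^2=2\sqrt{v_D}\,\big(\sqrt{v_D}-\mathbb E_j\sqrt{\varphi_P}\big)\le2\sqrt\lambda\,d'_j(D).$$
Two applications of the Cauchy--Schwarz inequality give $|\int\varphi h|\lesssim a\lambda\sqrt{W(D)}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Let $L\ge1$ be a large absolute constant. The number $\delta$ will be chosen after $L$. Call indices $j\le k$ \emph{near} if $\sum_{j\le l<k}r_l\le2L+2$. For near indices put $a=\sum_{j\le l<k}\eps_l$. By the Cauchy--Schwarz inequality and Lemma \ref{L3},
\begin{equation}\label{asq}
a^2\le(2L+2)\sum_{j\le l<k}\eps_l^2/r_l\le(2L+2)\,\omega(\delta),
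\end{equation}
so we may assume $a\le1/2$. By induction on $k$, the map $\Psi=\psi_{k-1}\circ\dots\circ\psi_j$ satisfies $1/2\le\Psi'\le2$ on $[-\frac14,\frac14]$, and the $C^{1/4}$ norm of $\log\Psi'$ there is at most $2a$.

For a function $B\ge0$ on $\mathbb R$ let $B^{(k)}$ be the measure $B(\tau_k(t))\tau_k'(t)\,dt$ on $T_k$. The inverse of $u_{k-1}\circ\dots\circ u_j$ belongs to $S$, so \eqref{inv} gives
$$v(B^{(k)})\le v\big(((B\circ\Psi)\Psi')^{(j)}\big).$$
Fix a smooth function $b$ with $\mathbf 1_{[-1/32,1/32]}\le b\le\mathbf 1_{[-1/8,1/8]}$. We draw three consequences, with absolute constants $C_0,C_1$.

First, $(b\circ\Psi)\Psi'\le2\cdot\mathbf 1_{[-1/4,1/4]}$ and $|T_0|=2r_0$. Hence
\begin{equation}\label{start}
v(b^{(k)})\le C_0\eta\qquad\text{if $0,k$ are near.}
\end{equation}
Secondly, $B=\mathbf 1_{[-1/64,1/64]}$ satisfies $(B\circ\Psi)\Psi'\le2b$. Hence
\begin{equation}\label{inner}
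\max(v_{Q_k},v_{D'_k})\le C_1v(b^{(j)})\qquad\text{if $j,k$ are near.}
\end{equation}
Put $\lambda=4C_0C_1\eta$ and call $j$ \emph{good} if $v_{D_j}\le\lambda$. Thirdly, $(b\circ\Psi)\Psi'-b$ is supported in $[-\frac14,\frac14]$, has integral zero, and has $C^{1/4}$ norm $O(a)$. By Lemma \ref{L5},
\begin{equation}\label{step}
v(b^{(k)})-v(b^{(j)})\lesssim\eta\,(W(D_j)+a^2)\qquad\text{if $j,k$ are near and $j$ is good.}
\end{equation}

Give the index $k$ the weight $r_k$. Split $\{0,\dots,n\}$ into consecutive blocks $\mathcal B_1,\dots,\mathcal B_p$ with weights in $[L,L+1]$, followed by a remainder of weight less than $L$. Possibly $p=0$. Put $k_0=0$. We choose good indices $k_i\in\mathcal B_i$ inductively so that
\begin{equation}\label{ind}
v(b^{(k_i)})\le2C_0\eta .
\end{equation}
For $i=0$ this inequality holds by \eqref{start}.

Suppose that $k_0,\dots,k_{i-1}$ are chosen. Every $k\in\mathcal B_i$ is near $k_{i-1}$, so $v_{D'_k}\le\lambda/2$ by \eqref{inner}. If $L$ is large, the second estimate of Lemma \ref{L4} shows that the good indices in $\mathcal B_i$ have weight at least $L/2$. Let $k_i$ be one of them with the least value of $W(D_k)$. The first estimate of Lemma \ref{L4} then gives $\sum_{l=1}^iW(D_{k_l})\lesssim1/L$. Apply \eqref{start} to $k_1$, and \eqref{step} to the pairs $k_l,k_{l+1}$ with $1\le l<i$. By the first inequality in \eqref{asq} and Lemma \ref{L3}, the corresponding terms $a^2$ add up to at most $(2L+2)\omega(\delta)$. Therefore
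$$v(b^{(k_i)})\le C_0\eta+C\eta\,\big(1/L+L\,\omega(\delta)\big)$$
with an absolute $C$. Taking $L$ large and then $\delta$ small gives \eqref{ind}.

Finally $n$ is near $k_p$, so $v_{Q_n}\le2C_0C_1\eta$ by \eqref{inner}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
We first find a hyperbolic fixed point by a standard argument (compare \cite{DKN1}). Take $h_1,h_2\in S$ mapping $I$ onto disjoint subintervals of its interior. The $2^n$ compositions of length $n$ map $I$ onto disjoint intervals. Hence, for a random sequence of indices, $\sum_n|h_{i_n}\circ\dots\circ h_{i_1}(I)|$ has finite mean. Along a sequence for which the sum is finite, the compositions have bounded distortion on $I$, because $\log h_1'$ and $\log h_2'$ are Lipschitz. So one of them, $h$, maps $I$ into its interior with $h'\le1/2$. Let $c$ be its fixed point. The iterates of $h$ have bounded distortion on $I$, and the orbit $Sc$ is dense in $X$.

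Let $z=g(c)$ with $g\in S$, and let $Q$ be an arc centred at $z$. For the least $l$ with $gh^l(I)\subset Q$, the length of $gh^l(I)$ is comparable to $|Q|$, with a constant independent of $Q$. By \eqref{inv} and bounded distortion,
\begin{equation}\label{target}
v_I\le C_z\,v_Q\qquad\text{for every arc $Q$ centred at $z$.}
\end{equation}

Take $\delta$ from Proposition \ref{P2}, and let $\Lambda\ge1$ be a Lipschitz constant for all $f_i^{-1}$. Choose a finite set $F\subset Sc$ meeting every open subinterval of $X$ of length $\delta/\Lambda$.

Let $\eta>0$. By the Lebesgue density theorem there are $r\in(0,\delta)$ and a set of positive measure of points $x$ such that $|P\setminus A|<\eta|P|$ for every arc $P$ with an endpoint at $x$ and length at most $r$. Let $J\subset X$ be an open interval shorter than $r$ with both endpoints in this set.

Choose a \emph{shortest} word $f_{i_0}\circ\dots\circ f_{i_{n-1}}$ sending some point of $F$ to a point $z_0\in J$. Let $T_0$ be the largest open interval in $J$ centred at $z_0$. It shares an endpoint with $J$, so $v_{T_0}<\eta$. Put $u_k=f_{i_k}^{-1}$ and define $T_k$ and $z_k$ by applying these maps in turn. Then $z_n\in F$.

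If $z_k\in T_j$ for some $j<k$, we could delete the letters $i_j,\dots,i_{k-1}$ and still send $z_n$ into $J$. So this does not happen. For the same reason $T_k$ misses $F$ when $k<n$. Hence $|T_k|\le\delta/\Lambda$ for $k<n$, and $|T_n|\le\delta$. We have built a $\delta$-chain. Proposition \ref{P2} and \eqref{target} give $v_I\lesssim\eta\max_{z\in F}C_z$. As $F$ does not depend on $\eta$, we conclude that $v_I=0$.
\end{proof}

\section{The proof of Theorem 3}

We include the inverses among the generators, so that $S=G$. For a minimal group of orientation preserving circle homeomorphisms one of the following holds \cite[Section 5.2]{Ghys}.
\begin{enumerate}[(I)]
\item The group is conjugate to a group of rotations.
\item It commutes with a homeomorphism $\theta$ of finite order, possibly the identity, which has a half-open arc $J$ as a fundamental domain, and all compact subarcs of $J$ are contractible.
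\end{enumerate}

\begin{proof}[Proof that \textup{(ii)} implies \textup{(i)}]
In case (I), the conjugate of the full rotation group commutes with $G$, so it consists of absolutely continuous maps. The average of the images of the Lebesgue measure over this compact group is absolutely continuous and $G$-invariant. It is stationary for every $m$.

In case (II), let $Y$ be the quotient of the circle by $\theta$, and let $\nu$ be the projection of the normalized Lebesgue measure on $J$. The powers of $\theta$ preserve null sets, so $G$ acts on $(Y,\nu)$ nonsingularly. Proposition \ref{P1}, applied to compact arcs almost filling $J$ and to $\theta$-invariant sets $A$, gives (SAT). Theorem \ref{T1} provides $m$ and a stationary measure on $Y$ equivalent to $\nu$. Its unique $\theta$-invariant lift $\mu$ is equivalent to the Lebesgue measure. The measure $m\mu$ is $\theta$-invariant and has the same projection, so $m\mu=\mu$.
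\end{proof}

\begin{proof}[Proof that \textup{(i)} implies \textup{(ii)}]
Let $m$ and $\mu$ be as in (i). We check that $\mu$ is the only $m$-stationary measure and that the Lebesgue measure is ergodic.

In case (I) the group is finitely generated and minimal, so it contains an element with irrational rotation number. Uniqueness follows by taking Fourier coefficients in the linearizing coordinate. That element alone is ergodic, by the theorem of Katok and Herman \cite{Her}.

In case (II) there is no invariant probability measure. For such groups the stationary measure of a fully supported distribution is unique \cite[Proposition 5.5]{DKN1}. By Proposition \ref{P1}, an invariant set of positive measure contains an arc up to a null set. By minimality it has full measure.

The set where the density of $\mu$ is positive is invariant up to null sets. Hence $\mu$ is equivalent to the Lebesgue measure. A homeomorphism commuting with $G$ preserves $\mu$, by uniqueness. It therefore maps null sets to null sets, and so it is absolutely continuous.
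\end{proof}

\section{The proof of Theorem 4}

Let $\mathbb P_x$ be the law of the sequence of symbols $\omega$ for the chain started at $x$, and put $f^n_\omega=f_{\omega_n}\circ\dots\circ f_{\omega_1}$. We use two results of \cite{Cz}, numbered as in its arXiv version. By Proposition 2 there, $\mathbb E_x|f^n_\omega(x)-f^n_\omega(y)|$ decays exponentially for sufficiently close $x,y\in[1-x_0,x_0]$. By Theorem 3 there, the empirical measures of the chain converge weakly to $\mu_*$ almost surely, for every starting point in $(0,1)$.

\begin{proof}[Proof of Theorem \ref{T4}]
The probabilities are bounded below, so $g\mu_*\ll\mu_*$ for all $g\in S$. By Theorem \ref{T1} it suffices to prove (SAT) for $\mu_*$.

Let $a_0<1<a_1$ be the slopes of $f_0$. Since $y_0(1-y_0)>x_0(1-x_0)$, we have $a_0a_1>1$. The map $f_0\circ f_1$ has successive slopes $a_0a_1,\ a_0^2,\ a_0a_1$, with breaks at $1-x_0$ and $f_1^{-1}(x_0)$. It therefore has a fixed point $c\in(1-x_0,x_0)$ attracting all of $(0,1)$.

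Let $V$ be a small interval centred at $c$. Then $|f^n_\omega(V)|$ decays exponentially $\mathbb P_c$-almost surely. By Dini continuity there are $\kappa>0$ and a set $\Omega$ with $\mathbb P_c(\Omega)\ge1/2$ such that $\mathbb P_x(Z)\ge\kappa\,\mathbb P_c(Z)$ for every $x\in V$ and every cylinder $Z$ meeting $\Omega$. Stationarity gives, for all Borel sets $B$ and all $n$,
\begin{equation}\label{minor}
\mu_*(B)\ge\kappa\int_\Omega\mu_*\big(V\cap(f^n_\omega)^{-1}B\big)\,\mathbb P_c(d\omega).
\end{equation}

Let $\mu_*(A)>0$ and put $\gamma=\inf_g\mu_*(V\setminus g^{-1}A)$. Take an open set $O\supset A$ and $B=O\setminus A$. The integrand in \eqref{minor} is at least $\gamma$ whenever $f^n_\omega(V)\subset O$. Almost surely this happens for a set of $n$ of lower density at least $\mu_*(O)$. Averaging over $n$ and using Fatou's lemma, we get $\mu_*(O\setminus A)\ge\kappa\gamma\mu_*(A)/2$. By outer regularity, $\gamma=0$.

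Given $\eps>0$, take an iterate $h$ of $f_0\circ f_1$ with $h\mu_*(V)>1-\eps$. Since $h\mu_*\ll\mu_*$ and $\gamma=0$, there is $g$ with $h\mu_*(V\setminus g^{-1}A)<\eps$. Then $\mu_*((gh)^{-1}A)>1-2\eps$, which proves (SAT).
\end{proof}

\section{Open problems}

Finite generation and smoothness are both needed in Proposition \ref{P1}. Minimal nonergodic actions are known for infinitely generated groups of smooth diffeomorphisms and for finitely generated groups of class $C^1$ (see \cite[Section 2.1]{DKN2}). In our proof smoothness enters mainly through Lemma \ref{L3}, where the second derivative must be square integrable. This excludes break points.

1. Does Proposition \ref{P1} hold for all finite systems of piecewise linear homeomorphisms?

The distribution in Theorem \ref{T3} cannot in general have a finite first moment in the word metric \cite{GL,DKN2}. Our construction says nothing about its tail and does not control the inverses of the chosen elements.

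2. When can $m$ be taken symmetric, or of finite entropy?

The stationary measure is found together with $m$, and only its class is prescribed.

3. Under (A1) and (A2), can the Lebesgue measure itself be made stationary?

\end{document}
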